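\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,multirow,algorithm,algpseudocode}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\tO}{\tilde{\mathcal O}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\PI}{\mathrm{PI}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Polynomial dimension dependence of\\ log-concave sampling without a warm start}
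\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that sampling from a smooth log-concave distribution takes polynomially many
gradient queries in the dimension $d$, even if the distribution is nearly isotropic and a mode
is given. Let $\kappa$ be the ratio of the smoothness constant to the Poincar\'e constant. For
$\kappa$ above a universal constant, every randomized algorithm needs
$\Omega(\min\{d,\sqrt{\kappa d}\})$ queries. Hence the $d^{o(1)}$ complexity now known under
strong log-concavity, under a log-Sobolev inequality, or from a warm start does not extend to
the log-concave setting. The bound holds for semi-smooth potentials of every H\"older exponent.
We also give a randomized Hamiltonian Monte Carlo method that uses $\tO((\kappa d)^{2/3})$
queries for smooth convex potentials, whereas earlier bounds from a mode are at least linear in
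$d$. The exponents $1/2$ and $2/3$ do not match. We show that the lower bound is tight for
$\kappa\le d$, up to subpolynomial factors, if strongly log-concave sampling can be fully
accelerated from a cold start.
\end{abstract}

\section{Introduction}

How many evaluations of $f$ and its gradient does it take to sample from
$\nu\propto\exp(-f)$ on $\R^d$? This question underlies much of computational Bayesian
statistics, and it is usually posed in four settings: $\nu$ is strongly log-concave, is
log-concave, satisfies a log-Sobolev inequality (LSI), or satisfies a Poincar\'e inequality
(PI). \citet{FYC} improved the dependence on $d$ in all four, for smooth and semi-smooth $f$,
through the proximal sampler of \citet{LST}. They asked whether it can be lowered further.

For smooth potentials, the answer in two of these settings is that no power of $d$ is needed.
\citet{OAI} samples well-conditioned strongly log-concave targets with $d^{o(1)}$ queries, and
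\citet{Guo} do the same under LSI. Under PI the latter bound requires a warm start. From a
minimizer of $f$ it becomes $d^{1+o(1)}$, and convexity of $f$ was not known to help. On the
other hand, to our knowledge no lower bound polynomial in $d$ was known for smooth log-concave
targets with bounded condition number. The complexity of sampling a smooth, nearly isotropic,
log-concave distribution could therefore have been anything from $d^{o(1)}$ to $d^{1+o(1)}$.

In this paper we rule out both extremes and place it between $d^{1/2}$ and $\tO(d^{2/3})$.

\paragraph{Contribution}
First, we prove the lower bound $\Omega(\min\{d,\sqrt{\kappa d}\})$ for all randomized
algorithms (Theorem~\ref{thm:lower}). The hard targets are close in total variation to
Gaussians, and the difficulty lies entirely in finding where their mass is. Second, we analyze
a discretized Hamiltonian Monte Carlo (HMC) method from a cold start
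(Theorem~\ref{thm:upper}). For smooth convex potentials it needs $\tO((\kappa d)^{2/3})$
queries, and for semi-smooth convex potentials it halves the exponent of $d$ in the PI bound
of \citet{FYC}. Third, we reduce the smooth problem to strongly log-concave sampling with
condition number $\tO(\kappa d)$. The same reduction gives a high-accuracy version of our upper
bound (Corollary~\ref{cor:high}). Table~\ref{tab} summarizes the results.

\begin{table}[ht]
\centering
\caption{Queries needed to sample a log-concave target to constant total variation error. The
potential is $\alpha$-semi-smooth and $\kappa$ is defined in \eqref{eq:kappa}; for $\alpha=1$
it equals $L_1/C_\PI$. The bounds of Fan et al.\ and Guo et al.\ do not use convexity.}
\label{tab}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|}
\hline
Assumption & Source & Complexity\\ \hline
\multirow{2}{*}{$\alpha=1$, warm start}
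 & \citet{Guo} & $\kappa\,(\kappa d)^{o(1)}$\\ \cline{2-3}
 & \citet{YGC} & $\tO(\sqrt\kappa\,d^{1/4})$\\ \hline
\multirow{4}{*}{$\alpha=1$, minimizer given}
 & \citet{FYC} & $\tO(\kappa d^{3/2})$\\ \cline{2-3}
 & \citet{Guo} & $(\kappa d)^{1+o(1)}$\\ \cline{2-3}
 & Theorem~\ref{thm:upper} & $\tO((\kappa d)^{2/3})$\\ \cline{2-3}
 & Theorem~\ref{thm:lower} & $\Omega(\min\{d,\sqrt{\kappa d}\})$\\ \hline
\multirow{3}{*}{$\alpha<1$, minimizer given}
 & \citet{FYC} & $\tO(\kappa d^{\frac{\alpha+2}{\alpha+1}})$\\ \cline{2-3}
 & Theorem~\ref{thm:upper} & $\tO((\kappa d)^{\frac{\alpha+2}{2\alpha+2}})$\\ \cline{2-3}
 & Theorem~\ref{thm:lower} & $\Omega(\min\{d,\sqrt{\kappa d}\})$\\ \hline
\end{tabular}
\end{table}

\paragraph{Related works}
\citet{Chewi} prove query lower bounds for Gaussian targets, which are logarithmic in $d$ at
fixed condition number. \citet{ZS} obtain $\exp(\Omega((\log d)^{1/3}))$ for general strongly
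log-concave targets. \citet{Guo} show that a stationary point of a non-convex potential is not
a sufficient initialization under PI, while a global minimizer is. Our lower bound concerns the
cost from a global minimizer. Its information-theoretic part adapts the Wishart argument of
\citet{BHSW}, which \citet{Chewi} brought to sampling. The new part is a convex construction
that hides an ill-conditioned linear system inside a well-conditioned distribution.

For strongly log-concave targets, the $\tO(\kappa\sqrt d)$ bounds of \citet{FYC} and \citet{AC}
were improved to $\tO(\kappa^{2/3}d^{1/3})$ by \citet{CCRZ}, and to $\tO(\sqrt\kappa\,d^{1/4})$
from a warm start by \citet{CCLZ} and \citet{YGC}. The last paper asks whether its warm start
can be removed under PI. Theorem~\ref{thm:lower} shows that this is impossible at the same
cost, even for convex $f$.

Our upper bound builds on the accelerated entropy estimate of \citet{Lu} and, most directly, on
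\citet{MSWW}. The second-derivative argument for the Wasserstein distance and the triangular
integration time come from these works, which treat exact dynamics; see also \citet{BR}. We
carry the argument over to a randomized integrator in the spirit of \citet{SL} and \citet{BM},
and to cold starts under PI.

\paragraph{Organization}
\S\ref{sec:bg} fixes the model. \S\ref{sec:lower} presents the lower bound, \S\ref{sec:upper}
the algorithm, and \S\ref{sec:red} the reduction. \S\ref{sec:end} lists open problems. Full
proofs are in the appendices.

\section{Background: log-concave sampling from a minimizer}\label{sec:bg}

Let $f$ be convex and $L_\alpha$-$\alpha$-semi-smooth for some $\alpha\in[0,1]$, meaning that
its subgradients satisfy
\begin{equation}\label{eq:semi}
\|f'(u)-f'(v)\|\le L_\alpha\|u-v\|^\alpha\qquad\text{for all }u,v\in\R^d .
\end{equation}
We call $f$ $L$-smooth when $\alpha=1$ and $L_1=L$. The target $\nu\propto e^{-f}$ satisfies PI
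with constant $C_\PI$ if $\mathrm{Var}_\nu(u)\le C_\PI^{-1}\E_\nu\|\nabla u\|^2$ for all smooth
$u$. Every log-concave distribution does so, and for $d\ge2$ the best constant obeys
$\|\mathrm{Cov}(\nu)\|\le C_\PI^{-1}\le C\log d\,\|\mathrm{Cov}(\nu)\|$ \citep{Klartag}. Our
results can thus also be read with a covariance bound in place of PI.

The problem has one scale-invariant parameter, which we normalize as
\begin{equation}\label{eq:kappa}
\kappa:=\frac{L_\alpha^{2/(\alpha+1)}}{C_\PI\;d^{(1-\alpha)/(1+\alpha)}} .
\end{equation}
Let $\cF_\alpha(d,\kappa)$ be the class of convex $f$ with $\min f=f(0)=0$ that satisfy
\eqref{eq:semi} with $L_\alpha=d^{(1-\alpha)/2}$ and PI with $C_\PI=1/\kappa$. Any instance with
a known minimizer takes this form after translation and scaling. The class is empty unless
$\kappa\ge1$. Indeed, for independent $X,X'\sim\nu$, integration by parts gives
\[
d/\kappa\le\E\|f'(X)\|^2=\tfrac12\E\|f'(X)-f'(X')\|^2\le d\kappa^\alpha .
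\]

A query at $x$ returns $f(x)$ and $f'(x)$. Algorithms know $d,\alpha,\kappa$ and may be
adaptive, randomized and computationally unbounded. We write
$\TV(\mu,\nu)=\sup_A|\mu(A)-\nu(A)|$, $H_\nu(\mu)$ for the KL divergence, $h(\cdot)$ for
differential entropy, and $W_2$ for the Wasserstein distance. For a potential $g$, $\nu_g$ is
the probability measure proportional to $e^{-g}$. The letters $c,C$ denote universal constants,
and $\tO$ hides powers of $\log(2\kappa d/\delta)$, where $\delta$ is the accuracy.

\section{Polynomial lower bound for semi-smooth convex potential}\label{sec:lower}

We construct a potential that looks like a function of an ill-conditioned quadratic wherever
an algorithm can query it, but is a well-conditioned quadratic where the target has its mass.
The first step joins two quadratics by taking the convex envelope of their minimum.

Let $Q$ be a positive definite $m\times m$ matrix with $\|Q\|\le9$, and let $\tau\ge1$ and
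$\Delta>0$. Put
\[
\Sigma=(Q+\tau^{-1}I)^{-1},\qquad \Sigma_\theta=(1-\theta)\Sigma+\theta Q^{-1},\qquad
M=Q(I+\tau Q)^{-1},
\]
\begin{equation}\label{eq:F}
F(y)=\min_{0\le\theta\le1}\Big\{\theta\Delta+\tfrac12y^\top\Sigma_\theta^{-1}y\Big\}.
\end{equation}

\begin{lemma}[Hiding a Gaussian]\label{lem:env}
$F$ is convex and $10$-smooth, and $\min F=F(0)=0$. On the open set $\{y^\top My>2\Delta\}$ it
equals $\Delta+\frac12y^\top Qy$. If $\Delta\ge20\tr(Q^{-1})/\tau$, then this set has
$\cN(0,\Sigma)$-measure at most $1/40$, and $\TV(\nu_F,\cN(0,\Sigma))\le1/40$.
\end{lemma}

We will center $F$ at a hidden point $x^*$. The algorithm is told a minimizer, so we must make
the origin a minimizer as well. To do so we add $n$ Gaussian coordinates. They raise the
typical value of the potential by about $n/2$, and we can flatten the potential below that level
at almost no cost. Let $\varphi(s)$ be $0$ for $s\le0$, $4s^2/n$ for $0\le s\le n/8$, and
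$s-n/16$ for $s\ge n/8$.

\begin{lemma}[Moving the minimizer]\label{lem:flat}
Let $G(x,w)=F(x-x^*)+\frac12\|w\|^2$ on $\R^m\times\R^n$, and suppose $G(0)\le n/8$. Then
$g=\varphi(G-G(0))$ is convex and $50$-smooth, $\min g=g(0)=0$, and $\TV(\nu_g,\nu_G)\le8/n$.
\end{lemma}

To cover $\alpha<1$ we also bound the gradient, by an operation along rays from the origin.

\begin{lemma}[Bounding the gradient]\label{lem:cap}
With $g$ as above and $d=m+n$, let
\begin{equation}\label{eq:f}
f(z)=\min_{s\ge1}\big\{s\,g(z/s)+41(s-1)d\big\}.
\end{equation}
Then $f$ is convex and $50$-smooth, $\min f=f(0)=0$, $\|\nabla f\|\le65\sqrt d$, and
$\TV(\nu_f,\nu_g)\le1/40$. Moreover, $\nabla f(z)=\nabla g(z/s)$ for every minimizing $s$.
\end{lemma}

Finally, we take $x^*$ to be the solution of a random linear system. The next lemma says that a
small multiple of $m$ matrix-vector products cannot get near this solution.

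\begin{lemma}[Wishart systems]\label{lem:wishart}
There is a universal $a\in(0,1/4]$ such that the following holds for all large $m$. Let
$W=XX^\top$, where $X$ is $m\times m$ with independent $\cN(0,1)$ entries.

1) With probability at least $0.99$, we have $\|W\|\le9m$, $\tr W^{-1}\le m/a$ and
$e_1^\top W^{-1}e_1\le1/a$.

2) Let $v_1,\dots,v_k$ be orthonormal, with $k\le am$ and each $v_i$ a function of
$Wv_1,\dots,Wv_{i-1}$. With probability at least $0.99$, the distance from $W^{-1}e_1$ to their
span is at least $\sqrt{am}$.
\end{lemma}

\begin{theorem}[Lower bound]\label{thm:lower}
There are universal constants $c,\kappa_0,d_0>0$ such that the following holds for
$\alpha\in[0,1]$, $\kappa\ge\kappa_0$ and $d\ge d_0$. If the output of an algorithm is within
total variation distance $1/2$ of $\nu_f$ for every $f\in\cF_\alpha(d,\kappa)$, then for some
$f$ in this class its expected number of queries is at least
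\[
c\,\min\{d,\sqrt{\kappa d}\}.
\]
\end{theorem}

\noindent\textbf{Sketch of proof for Theorem~\ref{thm:lower}:}
Take $Q=W/m$ and $\tau\asymp\min\{\kappa,d\}$. Since $\tr Q^{-1}\asymp m^2$,
Lemma~\ref{lem:env} needs $\Delta\gtrsim m^2/\tau$, while Lemma~\ref{lem:flat} allows
$\Delta\asymp d$. This permits $m\asymp\sqrt{\tau d}$. Far from $x^*$, a query reveals only one
product with $W$. By Lemma~\ref{lem:wishart}, an algorithm with $o(m)$ queries stays far from
$x^*$ and misses the mass of the target. The full proof is in \S\ref{app:lower}.

\medskip
In the original units, the bound reads
$\min\{d,\,(L_\alpha^{2/(\alpha+1)}/C_\PI)^{1/2}\,d^{\alpha/(\alpha+1)}\}$. For $\alpha=1$ and
$\kappa=\kappa_0$, the target has covariance between $I$ and $\kappa_0I$. Sampling it then takes
$\Omega(\sqrt d)$ queries from a mode, against $d^{o(1)}$ from a warm start.

\begin{remark}
The minimizer of the hard potential is not unique, but this is inessential. Adding the known
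term $\epsilon(\sqrt{1+\|z\|^2}-1)$ with a tiny $\epsilon$ makes the origin the only minimizer
and changes the target by an arbitrarily small amount in total variation. For $\alpha=1$ the
potential can also be made $C^\infty$: omit Lemma~\ref{lem:cap}, smooth $\varphi$, and mollify
$F$ at a tiny scale, which only adds a constant to $F$ where it is quadratic.
\end{remark}

\section{Improved complexity bounds for semi-smooth convex potential}\label{sec:upper}

A Gaussian start at the minimizer has divergence $\tO(d)$. Under PI, the usual $\chi^2$
analysis reduces the R\'enyi divergence by a constant per relaxation time, which costs a factor
$d$. We instead use Hamiltonian trajectories of duration about $\sqrt{\kappa\Delta}$ to remove a
constant fraction of a KL divergence $\Delta$.

\subsection{One round of randomized HMC}

For a step size $\eta$ and $u\in[0,1]$, define a force $K_u$ and an order $r$ by
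\begin{align*}
K_u(z)&=\nabla f\big(z-\tfrac12u^2\eta^2\nabla f(z)\big), & r&=3 &&\text{if }\alpha=1,\\
K_u(z)&=f'(z), & r&=1+\alpha &&\text{if }\alpha<1 .
\end{align*}
The shifted evaluation for $\alpha=1$ resembles the modified kicks of \citet{WHT}. Here its
coefficient depends on $u$, so that the third-order energy error cancels without any assumption
on third derivatives.

\begin{algorithm}[ht]
\caption{One round of randomized HMC}\label{alg}
\begin{algorithmic}[1]
\State \textbf{Input:} point $X_0$, duration $T$, number of steps $N$. Set $\eta=T/N$.
\State Sample $P_0\sim\cN(0,I)$, and sample $S\in[0,T]$ with density $2(T-t)/T^2$.
\State Sample $u_0,\dots,u_{N-1}$ uniformly from $[0,1]$, and set $s_j=(j+u_j)\eta$.
\State Move by $\dot X_t=P_t$. Keep $P_t$ constant, except that at each time $s_j$ it changes
by $-\eta K_{u_j}(X_{s_j})$.
\State \textbf{Return} $X_S$.
\end{algorithmic}
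\end{algorithm}

All random draws are independent, and a round makes at most $2N$ queries. For fixed $(u_j)$ the
motion is a composition of shears, so it preserves phase-space volume and entropy exactly. It
preserves the energy $\cH(x,p)=f(x)+\frac12\|p\|^2+d$ approximately.

\begin{lemma}[One step]\label{lem:step}
Let $f\in\cF_\alpha(d,\kappa)$ and $\eta\le1$. Start a step at $(x,p)$ with kick time $u\eta$,
and let $(x_s,p_s)$ be the state after time $s\eta$, for $s\in[0,1]$. Write $\cH=\cH(x,p)$.

1) $\E_u\cH(x_1,p_1)\le(1+C\eta^{r+1})\cH$, and $\E_u\cH(x_s,p_s)\le(1+C\eta^2)\cH$.

2) $|f(x_s)-f(x+s\eta p)|\le C\eta^2\cH$.

3) For $z=x+u\eta p$ and every $y$, $\ip{K_u(z)}{z-y}\ge f(z)-f(y)-C\eta^2\cH$.
\end{lemma}

Between kicks we use the following form of the estimate of \citet{Lu} and \citet{MSWW}. We
prove it without regularity assumptions, since the laws produced by the integrator need not be
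smooth.

\begin{lemma}[Free flight]\label{lem:flight}
Let $(X,P)$ and $\nu$ have finite second moments and finite differential entropies. Let
$X_t=X+tP$ and $\Phi(t)=\frac12W_2^2(\mathrm{law}(X_t),\nu)$. Then $\Phi$ is a quadratic
polynomial minus a convex function, and in the sense of distributions
\[
\Phi''(t)\le\E\|P\|^2+d\log(2\pi)-2h(X,P)+3h(X_t)-h(\nu).
\]
\end{lemma}

\begin{theorem}[Progress in one round]\label{thm:round}
Let $f\in\cF_\alpha(d,\kappa)$ and $X_0\sim\mu$, with $H_\nu(\mu)$ and $W_2(\mu,\nu)$ finite. If
$\omega:=\eta^2+T\eta^r\le1$, then the output law $\mu^+$ of Algorithm~\ref{alg} satisfies
\[
H_\nu(\mu^+)\le\frac23H_\nu(\mu)+\frac{W_2^2(\mu,\nu)}{3T^2}+C\omega\big(d+H_\nu(\mu)\big).
\]
\end{theorem}

\noindent\textbf{Sketch of proof for Theorem~\ref{thm:round}:}
Integrate $\Phi''$ twice along the numerical trajectory. The flights contribute entropy terms,
and by convexity the kicks contribute potential terms. Conservation of entropy and energy turns
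their sum into $2H_\nu(\mu)-3H_\nu(\mathrm{law}(X_t))$. The trajectory is never compared with the
exact flow, so no stability estimate is needed. The full proof is in \S\ref{app:round}.

\subsection{Sampling from a minimizer}

PI does not bound $W_2$ in terms of the KL divergence. It does so after we discard a small part
of the mass, which we do only in the analysis.

\begin{lemma}[Truncation]\label{lem:trunc}
Let $f\in\cF_\alpha(d,\kappa)$, $H_\nu(\mu)\le\Delta$ and $B\ge2$. There is a law $\mu'$ with
$\TV(\mu,\mu')\le1/B$, $H_\nu(\mu')\le\Delta$ and $W_2^2(\mu',\nu)\le4\kappa B(\Delta+1)^2$.
\end{lemma}

\begin{theorem}[Upper bound]\label{thm:upper}
Let $f\in\cF_\alpha(d,\kappa)$. Starting from $\cN(0,I)$, $\tO(1)$ rounds of
Algorithm~\ref{alg} with the schedule \eqref{eq:schedule} return a sample within total variation
distance $1/10$ of $\nu$. The number of queries is at most
\[
\tO\big((\kappa d)^{2/3}\big)\quad\text{if }\alpha=1,\qquad\qquad
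\tO\Big((\kappa d)^{\frac{\alpha+2}{2\alpha+2}}\Big)\quad\text{if }\alpha<1 .
\]
\end{theorem}

The proof is in \S\ref{app:upper}. For Lipschitz potentials the bound is $\tO(L_0^2/C_\PI)$,
which is a factor $d$ below \citet[Proposition 4]{FYC}.

\section{Reduction to strongly convex potentials}\label{sec:red}

Let $\alpha=1$. As in Gaussian cooling \citep{CV}, we add a weak quadratic term to $f$. We then
remove its effect with the two-sample rejection rule of \citet[Algorithm 2]{FYC}, using
concentration under PI in place of Gaussian concentration.

\begin{proposition}\label{prop:red}
Let $f\in\cF_1(d,\kappa)$ and $\delta\in(0,1/2)$. Suppose $\|x_0-\E_\nu X\|\le D$ and
$D\ge\sqrt{\kappa d}$. Put $s=\lceil C\log(1/\delta)\rceil$ and
\[
f_\lambda(x)=f(x)+\tfrac\lambda2\|x-x_0\|^2,\qquad \lambda=\big(12s^2\sqrt\kappa\,D\big)^{-1}.
\]
From $2s$ independent samples, each within total variation distance $\delta/(4s)$ of
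$\nu_{f_\lambda}$, one obtains a sample within distance $\delta$ of $\nu$ with no further
queries. The choice $x_0=0$, $D=4d\sqrt\kappa$ is always valid.
\end{proposition}

The potential $f_\lambda$ is strongly convex with condition number $\tO(\sqrt\kappa D)$. Its
minimizer may be treated as known. Indeed, accelerated gradient descent finds $\hat x$ with
$\|\nabla f_\lambda(\hat x)\|\le\epsilon\sqrt\lambda$ in $\tO(\lambda^{-1/2}\log(1/\epsilon))$
queries. Subtracting $\ip{\nabla f_\lambda(\hat x)}{x}$ makes $\hat x$ the exact minimizer and,
by LSI and Pinsker's inequality, moves the target by at most $\epsilon$ in total variation.

\citet[Result 1]{CCRZ} sample a $C^2$ strongly convex potential with condition number
$\kappa'$ to R\'enyi accuracy $\epsilon$ with
$\tO(\kappa'^{2/3}d^{1/3}\,\mathrm{polylog}(1/\epsilon))$ expected queries.
Theorem~\ref{thm:upper} provides a center with $D=\cO(\sqrt{\kappa d})$, and the two combine as
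follows.

\begin{corollary}[High accuracy]\label{cor:high}
For $f\in\cF_1(d,\kappa)\cap C^2$, total variation error $\delta$ can be reached with
$(\kappa d)^{2/3}\,\mathrm{polylog}(\kappa d/\delta)$ queries in expectation.
\end{corollary}

\begin{remark}\label{rem:tight}
With $x_0=0$ the condition number of $f_\lambda$ is $\tO(\kappa d)$. Suppose that smooth strongly
convex potentials with condition number $\kappa'$ can be sampled from their minimizer, to any
fixed accuracy, with $\sqrt{\kappa'}(\kappa'd)^{o(1)}$ queries. Then
Proposition~\ref{prop:red} and Theorem~\ref{thm:lower} show that the complexity of
$\cF_1(d,\kappa)$ is $(\kappa d)^{1/2+o(1)}$ for $\kappa_0\le\kappa\le d$. We do not prove this
supposition.
\end{remark}

\section{Concluding remark}\label{sec:end}

Smooth log-concave sampling from a mode has polynomial complexity in the dimension, and at
fixed condition number this complexity is sublinear. We have not determined the exponent, and
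three questions remain.
1) Is $\sqrt{\kappa d}$ attainable? Remark~\ref{rem:tight} gives one route. In our analysis the
only obstacle is the accumulated energy error $T\eta^3$ in Theorem~\ref{thm:round}, since all
other terms allow $\tO(\sqrt{\kappa d})$ queries.
2) Are semi-smooth potentials strictly harder than smooth ones with the same $\kappa$?
3) What is the complexity when the mean is given instead of a mode? Our hard instances become
easy to locate in that case.

\begin{thebibliography}{99}\small
\bibitem[Altschuler and Chewi(2024)]{AC} J.~Altschuler and S.~Chewi. Faster high-accuracy
log-concave sampling via algorithmic warm starts. \emph{J. ACM}, 2024.
\bibitem[Ambrosio et~al.(2008)]{AGS} L.~Ambrosio, N.~Gigli, and G.~Savar\'e. \emph{Gradient
Flows in Metric Spaces and in the Space of Probability Measures}. Birkh\"auser, 2008.
\bibitem[Bakry et~al.(2014)]{BGL} D.~Bakry, I.~Gentil, and M.~Ledoux. \emph{Analysis and
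Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem[Bou-Rabee(2026)]{BR} N.~Bou-Rabee. Breaking resonance: Square-root acceleration for
Metropolis-adjusted randomized Hamiltonian Monte Carlo. arXiv:2611.32322, 2026.
\bibitem[Bou-Rabee and Marsden(2025)]{BM} N.~Bou-Rabee and M.~Marsden. Unadjusted Hamiltonian
MCMC with stratified Monte Carlo time integration. \emph{Ann. Appl. Probab.}, 2025.
\bibitem[Braverman et~al.(2020)]{BHSW} M.~Braverman, E.~Hazan, M.~Simchowitz, and B.~Woodworth.
The gradient complexity of linear regression. \emph{COLT}, 2020.
\bibitem[Chen et~al.(2026a)]{CCLZ} F.~Chen, S.~Chewi, J.~Lu, and M.~S. Zhang. Accelerated
high-accuracy sampling from a warm start via the proximal bouncy particle sampler.
arXiv:2609.06905, 2026.
\bibitem[Chen et~al.(2026b)]{CCRZ} F.~Chen, S.~Chewi, A.~Rakhlin, and M.~S. Zhang. Exact
simulation of diffusions and improved algorithms for log-concave sampling. arXiv:2608.05022,
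2026.
\bibitem[Chewi et~al.(2023)]{Chewi} S.~Chewi, J.~de~Dios~Pont, J.~Li, C.~Lu, and S.~Narayanan.
Query lower bounds for log-concave sampling. arXiv:2304.02599, 2023.
\bibitem[Cousins and Vempala(2018)]{CV} B.~Cousins and S.~Vempala. Gaussian cooling and
$O^*(n^3)$ algorithms for volume and Gaussian volume. \emph{SIAM J. Comput.}, 2018.
\bibitem[Fan et~al.(2023)]{FYC} J.~Fan, B.~Yuan, and Y.~Chen. Improved dimension dependence of
a proximal algorithm for sampling. \emph{COLT}, 2023.
\bibitem[Guo et~al.(2026)]{Guo} W.~Guo, B.~Yuan, Y.~He, J.~Liang, M.~Tao, and Y.~Chen.
Subpolynomial-query proximal sampling beyond log-concavity. arXiv:2611.03442, 2026.
\bibitem[Klartag(2023)]{Klartag} B.~Klartag. Logarithmic bounds for isoperimetry and slices of
convex sets. \emph{Ars Inveniendi Analytica}, 2023.
\bibitem[Lee et~al.(2021)]{LST} Y.~T. Lee, R.~Shen, and K.~Tian. Structured logconcave sampling
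with a restricted Gaussian oracle. \emph{COLT}, 2021.
\bibitem[Liu(2020)]{Liu} Y.~Liu. The Poincar\'e inequality and quadratic
transportation-variance inequalities. \emph{Electron. J. Probab.}, 2020.
\bibitem[Lu(2026)]{Lu} J.~Lu. A sharp hypocoercive entropy decay estimate for underdamped
Langevin dynamics. arXiv preprint, 2026.
\bibitem[McCann(1997)]{McCann} R.~McCann. A convexity principle for interacting gases.
\emph{Adv. Math.}, 1997.
\bibitem[Milman(2009)]{Milman} E.~Milman. On the role of convexity in isoperimetry, spectral
gap and concentration. \emph{Invent. Math.}, 2009.
\bibitem[Mitra et~al.(2026)]{MSWW} S.~Mitra, V.~Srinivasan, X.~Wang, and A.~Wibisono.
Accelerated mixing time of randomized Hamiltonian Monte Carlo. arXiv:2607.12902, 2026.
\bibitem[OpenAI(2026)]{OAI} OpenAI. Subpolynomial query complexity for well-conditioned
log-concave sampling. Preprint, github.com/openai/math, 2026.
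\bibitem[Shen and Lee(2019)]{SL} R.~Shen and Y.~T. Lee. The randomized midpoint method for
log-concave sampling. \emph{NeurIPS}, 2019.
\bibitem[Wisdom et~al.(1996)]{WHT} J.~Wisdom, M.~Holman, and J.~Touma. Symplectic correctors.
\emph{Fields Inst. Commun.}, 1996.
\bibitem[Yuan et~al.(2026)]{YGC} B.~Yuan, W.~Guo, and Y.~Chen. Reflected proximal dynamics for
accelerated high-accuracy log-concave sampling and beyond. arXiv:2610.16248, 2026.
\bibitem[Zhou and Suzuki(2026)]{ZS} H.~Zhou and T.~Suzuki. Towards the query complexity of
sampling under strong log-concavity and log-Sobolev inequalities. arXiv:2611.05813, 2026.
\end{thebibliography}

\appendix

\section{Proof of technical lemmas}

We use two elementary facts.

\emph{(a) Smoothness of minima.} Suppose a convex function is the pointwise minimum, always
attained, of a family of $L$-smooth functions. Then it is $L$-smooth, and its gradient at $z$ is
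that of any member attaining the minimum at $z$. This holds because that member gives a
quadratic upper bound with curvature $L$ that touches the function at $z$.

\emph{(b) Suprema of exponentials.} If $\psi$ is $C^1$ on an interval $J$ with left endpoint
$s_0\in J$, then $\sup_Je^\psi\le e^{\psi(s_0)}+\int_J(\psi')_+e^\psi$.

\subsection{Proof of Lemma~\ref{lem:env}}
\begin{proof}
Put $A=Q^{-1}-\Sigma$ and $t=\tr(Q^{-1})/\tau$. On an eigenvector of $Q$ with eigenvalue $q$,
$A$ acts as $1/(q(1+\tau q))$. Hence $A\succ0$, $\Sigma_\theta=\Sigma+\theta A$, and
\[
QAQ=M,\qquad \tr(A\Sigma^{-1})=t,\qquad \tr(M\Sigma)=\sum_q\frac{\tau q}{(1+\tau q)^2}\le t .
\]
The expression in \eqref{eq:F} is jointly convex in $(y,\theta)$, so $F$ is convex. It is
nonnegative and vanishes at $(0,0)$. Since $\|\Sigma_\theta^{-1}\|\le\|\Sigma^{-1}\|\le10$,
fact (a) gives smoothness. The $\theta$-derivative at $\theta=1$ is $\Delta-\frac12y^\top My$.
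When this is negative, the minimum is at $\theta=1$ and $F(y)=\Delta+\frac12y^\top Qy$. By
Markov's inequality, this event has $\cN(0,\Sigma)$-probability at most $t/(2\Delta)\le1/40$.

For the last claim, let $Z_\theta=\int\exp(-\frac12y^\top\Sigma_\theta^{-1}y)\dd y$. Then
$Z_\theta/Z_0=\det(I+\theta A\Sigma^{-1})^{1/2}\le e^{\theta t/2}$. Apply fact (b) to
$\psi(\theta)=-\theta\Delta-\frac12y^\top\Sigma_\theta^{-1}y$, for which
$(\psi')_+\le\frac12y^\top\Sigma_\theta^{-1}A\Sigma_\theta^{-1}y$, and integrate over $y$:
\[
\int e^{-F}\le Z_0+\int_0^1e^{-\theta\Delta}Z_\theta\,\tfrac12\tr(A\Sigma_\theta^{-1})\dd\theta
\le Z_0\Big(1+\frac{t/2}{\Delta-t/2}\Big)=\frac{Z_0}{1-t/(2\Delta)} .
\]
Since $F(y)\le\frac12y^\top\Sigma^{-1}y$, we get $\nu_F\ge(1-\frac t{2\Delta})\,\cN(0,\Sigma)$,
which implies the total variation bound.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:flat}}
\begin{proof}
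The function $\varphi$ is convex, nondecreasing and nonnegative, so $g$ is convex and
$g\ge0=g(0)$. Since $G$ is nonnegative and $10$-smooth, $\|\nabla G\|^2\le20G$. The gradient
$\nabla g=\varphi'(G-G(0))\nabla G$ is locally Lipschitz. We have $0\le\varphi'\le1$ and
$\varphi''\le8/n$, and $\varphi''(G-G(0))=0$ when $G>n/4$. So the Hessian of $g$ has norm at
most $10+(8/n)\cdot5n=50$ almost everywhere.

Next, $g\ge G-G(0)-n/16$, with equality on $\{G\ge n/4\}$. Hence $\nu_g\ge\nu_G$ on that set.
Under $\nu_G$ the vector $w$ is standard Gaussian, so Chebyshev's inequality gives
$\TV(\nu_g,\nu_G)\le\Pr(\|w\|^2<n/2)\le8/n$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cap}}
\begin{proof}
The expression in \eqref{eq:f} is nonnegative, jointly convex in $(z,s)$, $50$-smooth in $z$,
and tends to infinity with $s$. So $f$ is convex, $\min f=f(0)=0$, and fact (a) gives smoothness
and the gradient formula. Write $u=z/s$. At a minimizing $s$ the $s$-derivative is nonnegative,
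that is, $\ip{\nabla g(u)}u-g(u)\le41d$. Since $g$ is convex and $50$-smooth with $g(0)=0$ and
$\nabla g(0)=0$, the left side is at least $\|\nabla g(u)\|^2/100$. Thus
$\|\nabla f\|\le\sqrt{4100d}\le65\sqrt d$.

Now apply fact (b) to $\psi(s)=-sg(z/s)-41(s-1)d$, for which $(\psi')_+\le\ip{\nabla g(u)}u$. A
change of variables and integration by parts give
\[
\int\ip{\nabla g(z/s)}{z/s}\,e^{-sg(z/s)}\dd z=d\,s^{d-1}\int e^{-sg}\le d\,e^{(s-1)d}\int e^{-g}.
\]
Hence $\int e^{-f}\le\big(1+d\int_1^\infty e^{-40(s-1)d}\dd s\big)\int e^{-g}
=\frac{41}{40}\int e^{-g}$. Since $f\le g$, we get $\nu_f\ge\frac{40}{41}\nu_g$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:wishart}}
\begin{proof}
Let $Y$ be a $p\times N$ standard Gaussian matrix with $p\le N$, and let $u$ be a unit vector.
Then
\begin{equation}\label{eq:chi}
1/\big(u^\top(YY^\top)^{-1}u\big)\sim\chi^2_{N-p+1},
\end{equation}
because for $u=e_1$ this is the squared distance from the first row to the span of the others.
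If $p=N$ and $S=YY^\top$, we also have
\begin{equation}\label{eq:ratio}
\|S^{-1}u\|^2=(u^\top S^{-1}u)^2(1+\rho),\qquad \rho\sim\chi^2_{N-1}/\chi^2_2,
\end{equation}
with independent numerator and denominator. To see this, take $u=e_1$ and split $Y$ into its
first row $y^\top$ and the remaining rows $Y_1$. Block inversion gives
$\rho=\|(Y_1Y_1^\top)^{-1}Y_1y\|^2$. Given $Y_1$, this has the law of
$\zeta^\top(Y_1Y_1^\top)^{-1}\zeta$ with $\zeta\sim\cN(0,I_{N-1})$, and \eqref{eq:chi} applies.

\emph{Part 1.} The bound $\|X\|\le3\sqrt m$ fails with probability at most $e^{-m/2}$, and
\eqref{eq:chi} handles $e_1^\top W^{-1}e_1$. For the trace, let $\zeta\sim\cN(0,I_m)$ be
independent of $W$. Jensen's inequality in an eigenbasis of $W$ gives
$\E_\zeta(\zeta^\top W^{-1}\zeta)^{1/4}\ge(\tr W^{-1})^{1/4}\,\E|\zeta_1|^{1/2}$. By
\eqref{eq:chi}, $\E(\zeta^\top W^{-1}\zeta)^{1/4}\le m^{1/4}\,\E|\zeta_1|^{-1/2}$. So
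$\E(\tr W^{-1})^{1/4}\le Cm^{1/4}$, and Markov's inequality completes Part 1 for small $a$.

\emph{Part 2.} We reveal more than the products $Wv_i$. Let
$V_i=\mathrm{span}(v_1,\dots,v_i)$. We construct orthonormal $u_1,u_2,\dots$ with spans $U_i$,
and let $X_i:U_i^\perp\to V_i^\perp$ be the compression of $X$, so that $X_0=X$. At step $i$
reveal
\[
\ell_i=\|X_{i-1}^\top v_i\|,\qquad u_i=X_{i-1}^\top v_i/\ell_i,\qquad
\xi_i=X_{i-1}u_i-\ell_iv_i\in V_i^\perp .
\]
In bases that begin with $u_i$ and $v_i$,
\begin{equation}\label{eq:block}
X_{i-1}=\begin{pmatrix}\ell_i&0\\ \xi_i&X_i\end{pmatrix}.
\end{equation}
Thus $Xu_j=\ell_jv_j+\xi_j$ and $X^\top v_i\in U_i$. So
$Wv_i=\sum_{j\le i}\ip{Xu_j}{v_i}Xu_j$ is determined by the revealed data, and so is $v_{i+1}$.
By induction and rotation invariance, the following holds given the data of earlier steps and
$u_i$: $\ell_i^2\sim\chi^2_{m-i+1}$, the vector $\xi_i$ and the matrix $X_i$ are standard
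Gaussian, and these three are independent.

Let $S_i=X_iX_i^\top$ and $b_0=e_1$. Define $c_i=\ip{b_{i-1}}{v_i}$ and
$b_i=b_{i-1}-c_iv_i-c_i\xi_i/\ell_i\in V_i^\perp$. By \eqref{eq:block},
$X_{i-1}^{-1}b_{i-1}=(c_i/\ell_i,\,X_i^{-1}b_i)$, and the $V_i^\perp$ component of
$S_{i-1}^{-1}b_{i-1}$ is $S_i^{-1}b_i$. Iterating,
\begin{equation}\label{eq:split}
e_1^\top W^{-1}e_1=\sum_{i\le k}\frac{c_i^2}{\ell_i^2}+b_k^\top S_k^{-1}b_k,\qquad
\mathrm{dist}(W^{-1}e_1,V_k)=\|S_k^{-1}b_k\| .
\end{equation}
For $i\le m/4$ we have $\E\ell_i^{-2}=1/(m-i-1)\le2/m$. Given the earlier steps, $\|b_i\|^2$ has
mean $\|b_{i-1}\|^2+c_i^2/(m-i-1)\le(1+2/m)\|b_{i-1}\|^2$. Hence $\E\|b_i\|^2\le2$ and
$\E\sum_{i\le k}c_i^2/\ell_i^2\le4a$.

Let $u=b_k/\|b_k\|$ (any unit vector of $V_k^\perp$ if $b_k=0$) and $q=u^\top S_k^{-1}u$. By
\eqref{eq:chi} and \eqref{eq:ratio}, there is a universal $\gamma>0$ such that each of the events
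\[
e_1^\top W^{-1}e_1\ge\gamma,\qquad q\ge\gamma,\qquad \|S_k^{-1}u\|^2\ge\gamma mq^2
\]
has probability at least $0.999$. If $a\le\gamma/8000$, so does
$\sum_{i\le k}c_i^2/\ell_i^2\le\gamma/2$. On all four events, \eqref{eq:split} gives
$\|b_k\|^2q\ge\gamma/2$, and then
$\|S_k^{-1}b_k\|^2\ge\|b_k\|^2\gamma mq^2\ge\gamma^3m/2$. It remains to take $a\le\gamma^3/2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:step}}
\begin{proof}
Put $R=\sqrt\cH\ge\sqrt d$. By \eqref{eq:semi}, for all $y,z$,
\begin{equation}\label{eq:taylor}
\|f'(y)-f'(z)\|\le R^{1-\alpha}\|y-z\|^\alpha,\qquad
0\le f(y)-f(z)-\ip{f'(z)}{y-z}\le R^{1-\alpha}\|y-z\|^{1+\alpha}.
\end{equation}
Let $g_u=f'(x+u\eta p)$ and $g=g_0$. Taking $z=x$ and $y=x-Rg/\|g\|$, and using $f(y)\ge0$, gives
$\|g\|\le2R$. Also $\|p\|\le\sqrt2R$, so $\delta_u:=g_u-g=\cO(\eta^\alpha R)$. Write
$K=K_u(x+u\eta p)=g_u+\cO(\eta^2R)$. Then
\[
x_s=x+s\eta p-(s-u)_+\eta^2K,\qquad p_s=p-\eta\mathbf 1_{u\le s}K .
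\]
Part 2 follows from \eqref{eq:taylor}. Moreover,
\[
\tfrac12\|p_s\|^2=\tfrac12\|p\|^2-\eta\mathbf 1_{u\le s}\ip p{g_u}+\cO(\eta^2R^2),\qquad
\E_u\big[\eta\mathbf 1_{u\le s}\ip p{g_u}\big]=f(x+s\eta p)-f(x),
\]
and together with Part 2 this proves the second bound in Part 1.

For Part 3, $K=f'(z')$, where $z'=z$ if $\alpha<1$ and $\|z'-z\|=\cO(\eta^2R)$ if $\alpha=1$.
Subtract $f(y)\ge f(z')+\ip K{y-z'}$ from $f(z)\le f(z')+\ip K{z-z'}+\cO(\eta^4R^2)$.

It remains to bound $e=\E_u\cH(x_1,p_1)-\cH$. If $\alpha<1$, then $K=g_u$. Expanding $f(x_1)$ at
$x+\eta p$ gives
\[
e=\eta^2\,\E_u\big[\tfrac12\|g_u\|^2-(1-u)\ip{g_1}{g_u}\big]+\cO(\eta^{2+2\alpha}R^2)
=\cO(\eta^{2+\alpha}R^2),
\]
because the expectation vanishes when $g_u$ and $g_1$ are replaced by $g$.

If $\alpha=1$, let $\gamma(u)=x+u\eta p-\frac12u^2\eta^2g$. Then
$K=\nabla f(\gamma(u))+\cO(\eta^3R)$ and $x_1-\gamma(1)=\eta^2(\frac12g-(1-u)K)$. Up to errors
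$\cO(\eta^4R^2)$,
\begin{align*}
f(\gamma(1))-f(x)&=\E_u\ip{\nabla f(\gamma(u))}{\gamma'(u)}
 \approx\E_u\big[\eta\ip Kp-u\eta^2\ip{g_u}g\big],\\
f(x_1)-f(\gamma(1))&\approx\eta^2\ip{g_1}{\tfrac12g-(1-u)g_u},\\
\tfrac12\|p_1\|^2-\tfrac12\|p\|^2&\approx-\eta\ip Kp+\tfrac12\eta^2\|g_u\|^2 .
\end{align*}
Add these, average over $u$, and substitute $g_u=g+\delta_u$. The terms $\|g\|^2$ cancel, and
products of two $\delta$'s are $\cO(\eta^2R^2)$. We obtain
\[
e=\eta^2\,\E_u\big[\big(-u-(1-u)+1\big)\ip g{\delta_u}\big]+\cO(\eta^4R^2)=\cO(\eta^4R^2).\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:flight}}
\begin{proof}
Write $\Phi(t)=\frac12\E\|X_t\|^2+\frac12\E_\nu\|Y\|^2-\Psi(t)$, where
$\Psi(t)=\sup\E\ip{X+tP}Y$ over couplings of $(X,P)$ with $Y\sim\nu$. As a supremum of affine
functions, $\Psi$ is convex. We must show that
\begin{equation}\label{eq:psi}
\Psi''(t)\ge2h(X,P)-3h(X_t)+h(\nu)-d\log(2\pi).
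\end{equation}

First suppose that $(X,P)$ is a bounded vector plus an independent $\cN(0,\epsilon I)$ vector.
Let $\rho_t$ be the density of $X_t$, and let $v_t(x)$ and $\Gamma_t(x)$ be the mean and
covariance of $P$ given $X_t=x$. Conditioning on $X_t=x$ tilts the bounded vector exponentially,
with an exponent affine in $x$. So these functions are smooth and, locally uniformly in $t$,
$\nabla v_t,\Gamma_t,\nabla\Gamma_t$ are bounded while $v_t,\nabla\log\rho_t$ grow at most
linearly. Free transport gives $\partial_t\rho+\dv(\rho v)=0$ and
$\partial_t(\rho v)+\dv(\rho(vv^\top+\Gamma))=0$. Therefore
\[
\partial_tv+(v\cdot\nabla)v=-\dv(\rho\Gamma)/\rho,
\]
and this field also grows at most linearly.

Fix $t$, and let $\nabla\phi$ be the Brenier map from $\rho_t$ to $\nu$. Solve
$\dot Z_s=v_s(Z_s)$ with $Z_t=X_t$, so that $Z_s\sim\rho_s$. The $C^2$ function
$s\mapsto\E\ip{Z_s}{\nabla\phi(X_t)}$ lies below $\Psi$ and touches it at $s=t$. Hence, if
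$\Psi$ is twice differentiable at $t$,
\[
\Psi''(t)\ge-\int\ip{\dv(\rho_t\Gamma_t)}{\nabla\phi}\ge\E\tr(\Gamma_t\nabla^2\phi)
\ge d+\E\log\det\Gamma_t+\E\log\det\nabla^2\phi .
\]
Here $\nabla^2\phi$ is the almost-everywhere Hessian, evaluated at $X_t$. In the middle step we
integrated by parts with a cutoff, which can be removed because $\nabla\phi\in L^2(\rho_t)$, and
dropped the positive semidefinite singular part of the Hessian. Gaussians maximize entropy for
a given covariance, so $\E\log\det\Gamma_t\ge2h(P\mid X_t)-d\log(2\pi e)$, where
$h(P\mid X_t)=h(X,P)-h(X_t)$. The Monge--Amp\`ere equation
$\rho_t=\nu(\nabla\phi)\det\nabla^2\phi$ holds $\rho_t$-almost everywhere \citep{McCann}, so
$\E\log\det\nabla^2\phi=h(\nu)-h(X_t)$. This proves \eqref{eq:psi} for almost every $t$. Since
$\Psi$ is convex, it holds in distributions.

In general, let $(X^n,P^n)$ be $(X,P)$ conditioned on the ball of radius $n$, plus an
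independent $\cN(0,I/n)$ vector. These laws converge in $W_2$, so $\Psi_n\to\Psi$ locally
uniformly. Convolution increases entropy, so $\liminf h(X^n,P^n)\ge h(X,P)$. Entropy is upper
semicontinuous in $W_2$, so $\limsup h(X_t^n)\le h(X_t)$, and $h(X^n_t)$ is bounded above
locally uniformly in $t$. Test \eqref{eq:psi} against a nonnegative function and apply Fatou's
lemma.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:trunc}}
\begin{proof}
Let $\varrho=\mathrm d\mu/\mathrm d\nu$, $\Lambda=B(\Delta+1)$ and $q=\mu(\varrho>e^\Lambda)$.
Since $\varrho\log\varrho\ge-1$, we have $\Lambda q\le\Delta+1$, so $q\le1/B$. Let $\mu'$ be
$\mu$ conditioned on $\{\varrho\le e^\Lambda\}$. Then $\TV(\mu,\mu')=q$, and
\[
H_\nu(\mu')\le\frac{\Delta-\Lambda q}{1-q}-\log(1-q)\le\frac{\Delta-(\Lambda-1)q}{1-q}\le\Delta .
\]
Also $\chi^2_\nu(\mu')\le2e^\Lambda$. Let $\mu'_t$ be the law of the Langevin diffusion started
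from $\mu'$, at time $t=\kappa\Lambda$. This diffusion is the $W_2$ gradient flow of $H_\nu$
\citep{AGS}, so $W_2^2(\mu',\mu'_t)\le tH_\nu(\mu')\le\kappa\Lambda\Delta$. PI gives
$\chi^2_\nu(\mu'_t)\le2e^{\Lambda-2t/\kappa}\le1$. It also gives
$W_2^2(\mu'_t,\nu)\le2\kappa\chi^2_\nu(\mu'_t)$ \citep{Liu}. Hence
$W_2^2(\mu',\nu)\le2\kappa\Lambda\Delta+4\kappa\le4\kappa B(\Delta+1)^2$.
\end{proof}

\section{Proof of main results}

\subsection{Proof of Theorem~\ref{thm:lower}}\label{app:lower}
\begin{proof}
\emph{The instance.} Let $a$ be as in Lemma~\ref{lem:wishart}, and put
\[
\tau=\min\{d,\kappa/\kappa_0\},\quad m=\Big\lfloor\frac{a^2\sqrt{\tau d}}{50}\Big\rfloor,\quad
n=d-m,\quad k=\lfloor am\rfloor,\quad \Delta=\frac{a^3d}{100},\quad \beta^2=\frac{ad}{16m}.
\]
For $d\ge d_0$, the integer $m$ is large, $\tau\le m^2$, and $n\ge\max\{d/2,320\}$. Draw $W$ as
in Lemma~\ref{lem:wishart}, and let $E_1$ be the event in Part 1 of that lemma. Set $Q=W/m$,
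$b=\beta e_1$ and $x^*=Q^{-1}b$. On $E_1$ we have $\|Q\|\le9$ and $\tr Q^{-1}\le m^2/a$, and so
\[
\frac{20\tr Q^{-1}}\tau\le\frac{a^3d}{125}\le\Delta,\qquad
G(0)\le\Delta+\tfrac12b^\top Q^{-1}b\le\Delta+\frac d{32}\le\frac n8 .
\]
Thus on $E_1$, Lemmas~\ref{lem:env}--\ref{lem:cap} apply and define a potential $f$ on $\R^d$.
They show that $\nu_f$ is within total variation distance $3/40$ of
$\cN(x^*,\Sigma)\otimes\cN(0,I_n)$, and that
\begin{equation}\label{eq:bulk}
\nu_f(\mathcal B)\ge0.9,\qquad \mathcal B:=\{(x,w):(x-x^*)^\top M(x-x^*)\le2\Delta\}.
\end{equation}

\emph{Membership in the class.} Two log-concave measures at total variation distance at most
$1/2$ have Poincar\'e constants within a universal factor of each other
\citep[Theorems 1.5 and 5.5]{Milman}. The Gaussian above has covariance at most $\tau I$, so
$\nu_f$ satisfies PI with $C_\PI^{-1}=C\tau$. Also
\[
\|\nabla f(u)-\nabla f(v)\|\le\min\{50\|u-v\|,130\sqrt d\}\le130\,d^{(1-\alpha)/2}\|u-v\|^\alpha .
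\]
Take $\kappa_0=130^2C$. After the fixed rescaling $z\mapsto130^{-1/(1+\alpha)}z$ of its
argument, which does not affect query counts, $f$ belongs to $\cF_\alpha(d,\kappa)$.

\emph{A simulated oracle.} Define $\tilde f$ by \eqref{eq:f}, with $g$ replaced by
\[
\tilde g(x,w)=\varphi\big(\tfrac12x^\top Qx-\ip bx+\tfrac12\|w\|^2\big).
\]
The value and gradient of $\tilde f$ at $(x,w)$ depend only on the values and gradients of
$\tilde g$ on the segment from $0$ to $(x,w)$. They are therefore determined by the single
product $Wx$.

Fix the random seed of the algorithm and run it against $\tilde f$ for at most $k-1$ queries.
Apply Gram--Schmidt to the $x$-components of its queries, followed by that of its output if it
has stopped, and insert arbitrary new directions where needed. This gives $v_1,\dots,v_k$ as in
Part 2 of Lemma~\ref{lem:wishart}, whose span $V$ contains all these components. Let $E_2$ be
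the event in that part. On $E_1\cap E_2$, the least eigenvalue of $M$ is
$(\|Q^{-1}\|+\tau)^{-1}\ge a/(2m^2)$, and every $x\in V$ has $\|x-x^*\|^2\ge\beta^2m^2\cdot am$.
Hence
\[
(x-x^*)^\top M(x-x^*)\ge\frac{a^3d}{32}>3\Delta\qquad\text{for all }x\in V .
\]
So $V\times\R^n$ is disjoint from $\mathcal B$. By Lemma~\ref{lem:env}, applied near $x-x^*$ and
at $-x^*$, we have $g=\tilde g$ in a neighborhood of $V\times\R^n$. This subspace is closed
under scaling, so $f$ and $\tilde f$ have the same values and gradients on it. Thus on
$E_1\cap E_2$ the run against $f$ agrees with the simulated run for $k-1$ queries. If it stops
by then, its output lies outside $\mathcal B$.

\emph{Conclusion.} Suppose the expected number of queries is at most $k/10$ for every potential
in the class. For each $W$ in $E_1$, the run against $f$ stops within $k-1$ queries with
probability at least $0.9$. By \eqref{eq:bulk}, its output lies in $\mathcal B$ with probability
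at least $0.4$. Both happen with probability at least $0.3$, and then $E_2$ fails. So
$\Pr(E_2^c)\ge0.99\cdot0.3$, which contradicts $\Pr(E_2)\ge0.99$. Finally,
$k/10\ge c\min\{d,\sqrt{\kappa d}\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:round}}\label{app:round}
\begin{proof}
\emph{Energy.} Since $f(x/2)\le f(x)/2$, we have $\E_\nu e^{f/2}\le2^d$. The Donsker--Varadhan
inequality then gives $\E_\mu f\le2H_\nu(\mu)+2d\log2$, so
$\cE:=\E\cH(X_0,P_0)\le3(d+H_\nu(\mu))$. By Lemma~\ref{lem:step}(1) and
$N\eta^{r+1}=T\eta^r\le1$, we have $\E\cH(X_t,P_t)\le(1+C\omega)\cE$ for $t\le T$. That is,
\begin{equation}\label{eq:energy}
\E\|P_t\|^2-d\le2\E_\mu f-2\E f(X_t)+C\omega\cE .
\end{equation}

\emph{Flights and kicks.} Condition on $u=(u_j)_j$. Write $\E^u$ and $h^u$ for the conditional
expectation and entropy, and $\Phi_u(t)$ for half the squared $W_2$ distance from the conditional
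law of $X_t$ to $\nu$. The motion is a volume-preserving bijection, so
$h^u(X_t,P_t)=h(\mu)+\frac d2\log(2\pi e)$. Between kicks, Lemma~\ref{lem:flight} gives
\[
\Phi_u''(t)\le\E^u\|P_t\|^2-d-2h(\mu)+3h^u(X_t)-h(\nu).
\]
At a kick time $s_j$, let $Y\sim\nu$ be the image of $X=X_{s_j}$ under the Brenier map, and let
$P^-$ and $P^+$ be the momenta before and after the kick. For small $t\ge0$ we have
$\Phi_u(s_j\pm t)\le\frac12\E^u\|X\pm tP^\pm-Y\|^2$, with equality at $t=0$. With
Lemma~\ref{lem:step}(3), this gives
\[
\Phi_u'(s_j+)-\Phi_u'(s_j-)\le\E^u\ip{X-Y}{P^+-P^-}
\le-\eta\big(\E^uf(X_{s_j})-\E_\nu f-C\eta^2\E^u\cH(X_{j\eta},P_{j\eta})\big).
\]
The same comparison gives $\Phi_u'(0+)\le0$, since $P_0$ is centered and independent of $X_0$.

\emph{Averaging.} Insert these bounds into
\[
0\le\Phi_u(T)=\Phi_u(0)+T\Phi_u'(0+)+\int_{(0,T)}(T-t)\,\Phi_u''(\mathrm dt),
\]
and average over $u$. Entropy is concave, so $\E h^u(X_t)\le h(X_t)$. The variable $u_j$ is
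independent of the state at time $j\eta$, so
\[
\eta\,\E\big[(T-s_j)(f(X_{s_j})-\E_\nu f)\big]
=\int_{j\eta}^{(j+1)\eta}(T-t)\big(\E f(X_{j\eta}+(t-j\eta)P_{j\eta})-\E_\nu f\big)\dd t .
\]
By Lemma~\ref{lem:step}(2), the expectation of $f$ on the right is at least
$\E f(X_t)-C\eta^2\cE$. Hence
\[
0\le\tfrac12W_2^2(\mu,\nu)+\int_0^T(T-t)\Big[\E\|P_t\|^2-d-2h(\mu)+3h(X_t)-h(\nu)
-\E f(X_t)+\E_\nu f+C\omega\cE\Big]\dd t .
\]
Recall that $H_\nu(\rho)=\E_\rho f-h(\rho)-\E_\nu f+h(\nu)$. By \eqref{eq:energy}, the bracket is
at most $2H_\nu(\mu)-3H_\nu(\mathrm{law}(X_t))+C\omega\cE$. Multiply by $2/(3T^2)$. Since
$\mu^+$ is the mixture of the laws of $X_t$ with weights $2(T-t)/T^2$, convexity of $H_\nu$
finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}\label{app:upper}
\begin{proof}
Let $\mu_0=\cN(0,I)$. Since $f(x)\le d^{(1-\alpha)/2}\|x\|^{1+\alpha}$, we have
$\E_{\mu_0}f\le d$. Since $\mathrm{Cov}(\nu)\preceq\kappa I$, we have
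$h(\nu)-h(\mu_0)\le\frac d2\log\kappa$. As $f\ge0$, it follows that
$H_\nu(\mu_0)\le\Delta_0:=d\log(e\kappa)$.

Let $\Delta_i=0.9^i\Delta_0$, let $J$ be the first index with $\Delta_J\le1/200$, and let
$B=20J$. For $0\le i<J$ and a small constant $c$, run Algorithm~\ref{alg} with
\begin{equation}\label{eq:schedule}
T_i=4(\Delta_i+1)\sqrt{\frac{\kappa B}{\Delta_i}},\qquad
N_i=\Big\lceil T_i\max\big\{\omega_i^{-1/2},(T_i/\omega_i)^{1/r}\big\}\Big\rceil,\qquad
\omega_i=\frac{c\,\Delta_i}{d+\Delta_i}.
\end{equation}
Then $\eta^2+T_i\eta^r\le2\omega_i$.

We claim that the law $\mu_i$ after $i$ rounds is within total variation distance $i/B$ of a law
$\bar\mu_i$ with $H_\nu(\bar\mu_i)\le\Delta_i$. This holds for $i=0$. Given $\bar\mu_i$, truncate
it by Lemma~\ref{lem:trunc}, and let $\bar\mu_{i+1}$ be the result of running the next round from
the truncated law. By data processing, the distance grows by at most $1/B$. For small $c$,
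Theorem~\ref{thm:round} gives
\[
H_\nu(\bar\mu_{i+1})\le\big(\tfrac23+\tfrac1{12}+2Cc\big)\Delta_i\le\Delta_{i+1},
\]
which proves the claim. By Pinsker's inequality, $\TV(\mu_J,\nu)\le1/20+1/20$.

For $i<J$ we have $1/200<\Delta_i\le\tO(d)$, so $T_i=\tO(\sqrt{\kappa\Delta_i})$ and
$1/\omega_i=\tO(d/\Delta_i)$. Since $r\ge1$,
\[
N_i=\tO\Big(\sqrt{\kappa d}+\kappa^{\frac{r+1}{2r}}\Delta_i^{\frac{r-1}{2r}}d^{\frac1r}\Big)
=\tO\Big((\kappa d)^{\frac{r+1}{2r}}\Big).
\]
Summing over the $J=\tO(1)$ rounds, with $r=3$ or $r=1+\alpha$, gives the two bounds.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:red}}
\begin{proof}
Let $\rho(x)=\|x-x_0\|$, $\bar\rho=\E_\nu\rho\le2D$, and $Y=|\rho-\bar\rho|/\sqrt\kappa$. PI gives
$\nu(Y\ge y)\le6e^{-y}$ \citep[\S4.4]{BGL}. Put $q=\frac\lambda2(\rho^2-\bar\rho^2)$ and
$A=\{Y\le s\}$, so that $\nu_{f_\lambda}\propto e^{-q}\nu$. On $A$ we have
$|q|\le\lambda s\sqrt\kappa\,(2D+s\sqrt\kappa/2)\le1/4$. Everywhere,
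$-q\le\lambda\bar\rho\,|\rho-\bar\rho|\le Y/6$. It follows that $\nu(A^c)$ and
$\nu_{f_\lambda}(A^c)$ are both at most $Ce^{-5s/6}$.

Group the samples into $s$ pairs $(x,z)$. Accept $x$ with probability
$\min\{1,\frac12e^{q(x)-q(z)}\}$, which does not depend on $\bar\rho$. Return the first accepted
point, or $x_0$ if there is none. For $x,z\in A$ we have $\frac12e^{q(x)-q(z)}\in[0.3,1]$. So if
all samples had law $\nu_{f_\lambda}(\cdot\mid A)$, an accepted point would have law exactly
$\nu(\cdot\mid A)$. The total error is therefore at most
$\delta/2+Cse^{-5s/6}+0.7^s\le\delta$.

It remains to bound the mean $\bar x=\E_\nu X$. For $X\sim\nu$, let $Z=\frac d{d+1}X$. Since $f$
is nondecreasing along rays from the origin, $Z$ has density at most $(1+1/d)^d\nu\le e\nu$. So
$\E\ip u{Z-\bar x}^2\le e\kappa$ for every unit vector $u$. As $\E Z-\bar x=-\bar x/(d+1)$, we get
$\|\bar x\|\le(d+1)\sqrt{e\kappa}\le4d\sqrt\kappa$.
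\end{proof}

\subsection{Proof of Corollary~\ref{cor:high}}
\begin{proof}
Run the algorithm of Theorem~\ref{thm:upper} independently $\cO(\log(1/\delta))$ times. By
Markov's inequality, each output lies within $4\sqrt{\kappa d}$ of the mean with probability at
least $1-\frac1{16}-\frac1{10}>0.8$. With probability $1-\delta/2$, more than half of them do.
Choose an output that is within $8\sqrt{\kappa d}$ of more than half of the outputs, or the
origin if there is none. Let $x_0$ be its projection onto the ball of radius $4d\sqrt\kappa$
around the origin, which contains the mean. On the event above, $x_0$ is within
$D=12\sqrt{\kappa d}$ of the mean.

Apply Proposition~\ref{prop:red} with accuracy $\delta/2$. The potential $f_\lambda$ has
condition number $\kappa'=\tO(\kappa\sqrt d)$. The sampler of \citet{CCRZ} produces each of the
required samples with $\tO(\kappa'^{2/3}d^{1/3})=\tO((\kappa d)^{2/3})$ expected queries.
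\end{proof}

\end{document}
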